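\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\fq}{\mathbb F_q}
\newcommand{\cfq}{\overline{\mathbb F}_q}
\newcommand{\A}{\mathbb A}
\newcommand{\Pp}{\mathbb P}
\newcommand{\K}{\mathbb K}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\bl}{{\boldsymbol\lambda}}
\newcommand{\pD}{{}^{\mathrm p}\!D}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\ord}{ord}

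\begin{document}

\title[Factorization on thin families]{Factorization patterns on thin
families of polynomials over a fixed finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all but $\varepsilon n$ coefficients of an irreducible
polynomial of $\fq[T]$ of degree $n$ can be prescribed, in arbitrary
positions, once $n$ and the characteristic exceed a constant depending
only on $\varepsilon$. The only prescriptions excluded are those which
force the polynomial into $T\fq[T]$ or into some $\fq[T^l]$, $l\ge2$.
The same holds for every factorization pattern without small parts. The
proof rests on a cohomological vanishing theorem for arbitrary linear
families of dimension $\varepsilon n$. This theorem also gives a power
saving for the M\"obius function on every such family which has no large
composite subfamily.
\end{abstract}

\maketitle

\section{Introduction}

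Let $\fq$ be a finite field of characteristic $p$. A polynomial of
degree $n$ has factorization pattern
$\bl:=1^{\lambda_1}\cdots n^{\lambda_n}$ if it has $\lambda_i$
irreducible factors of degree $i$ for each $i$. Write $\cT(\bl)$ for the
probability that an element of the symmetric group $\mathbb S_n$ has
cycle type $\bl$. A \emph{linear family} is an affine subspace $\cA$ of
the space of monic polynomials of degree $n$ of $\fq[T]$, and
$\cA^{sq}_\bl$ is the set of its square--free elements with pattern
$\bl$.

Cohen \cite{Coh72} gave conditions under which a proportion close to
$\cT(\bl)$ of a linear family has pattern $\bl$, when $q$ is large with
respect to $n$. Explicit estimates appear in \cite{CMP17}. Matera,
P\'erez and Privitelli \cite{MPP18} extended them to nonlinear families,
in response to a problem of Gao, Howell and Panario \cite{GHP99}. None
of these estimates applies when the field is fixed and $n$ grows.

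For a fixed field, the basic question is how many coefficients of an
irreducible polynomial can be prescribed; see \cite{Gra} for its
history. The Riemann hypothesis allows one to prescribe almost $n/2$ of
them if they are the first and the last ones (cf.\ \cite{Hay65}).
Arbitrary positions are harder. The case of one coefficient is the
Hansen--Mullen conjecture, proved for large $n$ by Wan \cite{Wan97}.
Pollack \cite{Pol13} reached $(1-\varepsilon)\sqrt n$ coefficients. Ha
\cite{Ha16}, adapting work of Bourgain on the digits of primes, reached
$(1/4-\varepsilon)n$ for $q\ge q_0(\varepsilon)$. Likewise, the
exponential sum bounds of \cite{BL19,Por18} give cancellation of the
M\"obius function $\mu$ on arbitrary linear families up to codimension
about $n/4$. Even with square--root bounds for exponential sums, these
arguments would stop at $n/2$.

Thinner families have been treated when they have a special structure.
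Sawin and Shusterman \cite{SS22} deal with $\mu$ on arithmetic
progressions for $q$ large with respect to $p$, and Sawin \cite{Saw24}
deals with primes in progressions to square--free moduli. The estimates
of \cite{Saw21} for primes in short intervals need $q$ to exceed a power
of $n$.

Our first result replaces the proportion $1/4-\varepsilon$ by
$1-\varepsilon$, in large characteristic. Call $\bl$
\emph{$\varepsilon$--rough} if $\lambda_i=0$ for all $i<\varepsilon n$.
The pattern of the irreducible polynomials is $\varepsilon$--rough, with
$\cT(\bl)=1/n$.

\begin{theorem}\label{th:main}
For each $0<\varepsilon<1$ there are $c,C>0$ with the following
property. Let $p,n\ge C$ and let $I\subset\{0,\dots,n-1\}$ have at least
$\varepsilon n$ elements. Let $\cA$ be the family of monic polynomials of
degree $n$ of $\fq[T]$ whose coefficients of index outside $I$ take given
values. Assume that $\cA\not\subset T\fq[T]$ and
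$\cA\not\subset\fq[T^l]$ for all $l\ge2$. Then, for every
$\varepsilon$--rough pattern $\bl$,
$$|\cA^{sq}_\bl|\ge\cT(\bl)\,|\cA|\,(\log n)^{-C}.$$
In particular, $\cA$ contains an irreducible polynomial. If, in addition,
every residue class to every modulus $l\ge2$ misses at least
$\varepsilon n$ elements of $I$, then
$$\big||\cA^{sq}_\bl|-\cT(\bl)\,|\cA|\big|\le\cT(\bl)\,|\cA|\,q^{-c}.$$
\end{theorem}

Neither the hypotheses on $\cA$ nor a lower bound for $p$ can be omitted
(see Section \ref{sec:examples}).

Most of the proof applies to all linear families. Call a linear family
\emph{composite} if the quotients of its elements generate a proper
subfield of $\fq(T)$ over $\fq$. On such a family $\mu$ may have constant
sign. Our second result shows that composite subfamilies are the only
source of bias.

\begin{theorem}\label{th:linear}
For $0<3\eta\le\varepsilon<1$ there are $c,C>0$ with the following
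property. Let $p,n\ge C$. Let $\cA$ be a linear family of dimension at
least $\varepsilon n$ with no composite linear subfamily of codimension
at most $\eta n$. Then
$$\Big|\sum_{f\in\cA}\mu(f)\Big|\le|\cA|\,q^{-cn}.$$
Assume further that no linear subfamily of codimension at most $\eta n$
has a common irreducible factor of degree at least $\varepsilon n$. Then,
for all $\varepsilon$--rough $\bl$ and $\bl'$,
$$\bigg|\frac{|\cA^{sq}_\bl|}{\cT(\bl)}-
\frac{|\cA^{sq}_{\bl'}|}{\cT(\bl')}\bigg|\le|\cA|\,q^{-cn}.$$
\end{theorem}

We claim no lower bound in this generality, since every element of a
linear family may have a small factor.

As in \cite{CMP17,MPP18,Saw21}, we study the variety of ordered roots of
the elements of the family. Those papers rely on a compactification with
small singular locus. For an arbitrary linear family the singularities
may have bounded codimension, so we bound only a part of the cohomology:
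the part on which many disjoint transpositions act by $-1$. Artin's
vanishing theorem reduces this to a local question at polynomials with
many generic double roots. There, each double root lowers the
cohomological degree by one, while all the other singularities depend on
few parameters. To keep $q$ fixed, we write $\mu$ as a Ramanujan sum,
which leaves at most $C^n$ Frobenius eigenvalues.

The description of arithmetic functions through isotypic components is
taken from \cite{Saw21}, and the passage from $\mu$ to primes follows the
scheme of \cite{SS22}. Vanishing in a linear range of degrees and
low--degree parametrizations are also combined, by other means, in the
work of Gou, Wang and Xu on prime pairs \cite{GWX26}.

Section \ref{sec:tools} contains the tools we need. Section
\ref{sec:geometry} studies the geometry of linear families, and Section
\ref{sec:cohomology} proves the vanishing theorem. Theorems
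\ref{th:linear} and \ref{th:main} are proved in Sections
\ref{sec:patterns} and \ref{sec:prescribed} respectively. Section
\ref{sec:examples} gives examples.

\section{Tools from algebraic geometry}\label{sec:tools}

We assume that $p$ is odd. The degree of a variety is the sum of the
degrees of its irreducible components. It satisfies the B\'ezout
inequality \cite{Hei83}, and for closed $Z\subset\A^N$ over $\cfq$ we have
(see, e.g., \cite[Lemma 2.1]{CM06})
\begin{equation}\label{eq:points}
|Z\cap\fq^N|\le\deg Z\cdot q^{\dim Z}.
\end{equation}
Sheaves are constructible $\Ql$--sheaves, where $\ell\ne p$, and we fix an
isomorphism $\Ql\simeq\mathbb C$. Fix a nontrivial additive character
$\mathbf e$ of $\mathbb F_p$, extended to finite fields by the trace. We
write $\cL_{\mathbf e}(\varphi)$ for the Artin--Schreier sheaf of a
function $\varphi$, extended by zero at its poles. We write
$\cL_\chi(\varphi)$ for its quadratic Kummer sheaf, extended by zero at
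its zeros.

\subsection{From large fields to a fixed field}
A sequence $(s_\nu)_{\nu\ge1}$ has \emph{complexity} at most $\Delta$ if
$s_\nu=\sum n_\beta\beta^\nu$, a finite sum over distinct
$\beta\in\mathbb C^*$ with $\sum|n_\beta|\le\Delta$.

\begin{lemma}\label{lem:transfer}
If $(s_\nu)$ has complexity at most $\Delta$ and $s_\nu q^{-\nu\theta}$ is
bounded, then $|s_1|\le\Delta q^\theta$.
\end{lemma}
\begin{proof}
The series $\sum s_\nu x^\nu$ converges for $|x|<q^{-\theta}$ and has a
pole at $1/\beta$ whenever $n_\beta\ne0$. Hence $|\beta|\le q^\theta$ for
these $\beta$.
\end{proof}

Let $Z\subset\A^N$ be defined over $\fq$ by $N'$ equations of degree at
most $2$, and let $\varphi$ be a linear form. By \cite[Theorem 12]{Kat01}
(see also \cite{WZ25}), the sum of the dimensions of the groups
$H^i_c(Z_{\cfq},\cL_{\mathbf e}(\varphi))$ is at most $C_0^{N+N'}$, with
$C_0$ an absolute constant. By the trace formula,
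\begin{equation}\label{eq:katz}
\Big(\sum_{x\in Z(\mathbb F_{q^\nu})}\mathbf e(\varphi(x))\Big)_{\nu\ge1}
\ \text{has complexity at most }C_0^{N+N'}.
\end{equation}

\subsection{Perverse degrees}
Here varieties are defined over an algebraically closed field. A complex
lies in $\pD^{\le j}$ if, for each $i$, its $i$th cohomology sheaf has
support of dimension at most $j-i$. Verdier duality $\mathbb D$ exchanges
$\pD^{\le j}$ and $\pD^{\ge-j}$. We use the following facts about
$\cM\in\pD^{\ge j}(Z)$; see \cite[\S\S2.2, 4.1]{BBD}.
\begin{itemize}
\item[(P1)] The restriction of $\cM$ to a subvariety locally defined by
$m$ equations lies in $\pD^{\ge j-m}$.
\item[(P2)] If $i\colon Z_0\to Z$ is a closed immersion, then $i^!\cM$ is
concentrated in ordinary degrees $\ge j-\dim Z_0$.
\item[(P3)] If $Z$ is affine, then $H^i_c(Z,\cM)=0$ for $i<j$ (Artin).
\end{itemize}
For a closed point $x$, the local cohomology $H^j_x(Z,\cF)$ is dual to the
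stalk of $\mathbb D\cF$ at $x$ in degree $-j$. For a sheaf $\cF$ it
vanishes when $j>2\dim Z$.

Finally, the relative Fourier transforms on $Z\times\A^1$ defined with and
without compact supports agree \cite[Th\'eor\`eme 1.3.1.1]{Lau87}. Hence
the Fourier transform commutes with both $j_!$ and $Rj_*$, for an open
immersion $j$ of bases.

\subsection{A local vanishing lemma}

\begin{lemma}\label{lem:local}
Let $\cG$ be a sheaf on a variety $\Pi$ and let $o\in\Pi$ be a closed
point. Let $P_1,\dots,P_m\in\cO(\Pi)[y]$ be monic. Assume that each $P_i$
specializes to a power of $y$ at $o$, and has a simple root at every
geometric point where $\cG\ne0$. Let $L\subset\Pi\times\A^m$ contain
$x:=(o,0)$ and be defined by equations of degree at most $1$ in
$y_1,\dots,y_m$. Then
$$H^j_x\Big(L,\ \cG\otimes\bigotimes_i\cL_\chi(P_i(y_i))\Big)=0
\quad\text{for }j>2\dim\Pi+m.$$
\end{lemma}
\begin{proof}
We first prove the same bound for $H^j_x(\Pi\times\A^m,\cH)$, where
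$$\cH:=\cG\otimes\bigotimes_i\mathcal N_i,\qquad
\mathcal N_i:=\cL_\chi(P_i(y_i))\otimes\cL_{\mathbf e}(\omega_iy_i),$$
and the $\omega_i\colon\Pi\to\Pp^1$ are arbitrary morphisms. We use
induction on $m$, the case $m=0$ being known. Write
$\cH=\cH_1\otimes\mathcal N_m$, with $\cH_1$ on
$\Pi_1:=\Pi\times\A^{m-1}$, and let $x_1\in\Pi_1$ be the image of $x$.
Extend $\cH$ by zero to $\Pi_1\times\Pp^1$, and let $i$ be the inclusion
of $\{x_1\}\times\Pp^1$.

Suppose that $\omega_m(o)\ne\infty$. Then $\cL_{\mathbf e}(\omega_my_m)$
is lisse near $x$, so we may assume $\omega_m=0$. With $b:=\deg P_m$, the
function $P_m/y^b$ is a unit near $\{x_1\}\times(\Pp^1\setminus0)$ and
equals $1$ on it. So on $\Pp^1\setminus0$ the complex $i^!\cH$ is
$R\Gamma_{x_1}(\cH_1)\otimes\cL_\chi(y^b)$, extended by zero at $\infty$.
Its cohomology on $\Pp^1\setminus0$ vanishes, for either parity of $b$.

Suppose that $\omega_m(o)=\infty$. Up to a shift,
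$\cH_1\otimes\cL_{\mathbf e}(\omega_my_m)$ is the Fourier transform of a
sheaf on the graph of $\omega_m$ over $\{\omega_m\ne\infty\}$. This graph
is closed in $\Pi_1\times\A^1$. So the extensions $j_!$ and $Rj_*$ across
$\omega_m=\infty$ agree for that sheaf, and hence for its transform. As
$\cL_\chi(P_m)$ is lisse near $\{x_1\}\times\mathbb G_m$, the complex
$i^!\cH$ is supported on $\{0,\infty\}$.

In both cases $R\Gamma_x(\cH)$ is a direct summand of
$$R\Gamma(\Pp^1,i^!\cH)=R\Gamma_{x_1}(\cH_1\otimes R\mathrm{pr}_!\mathcal N_m),$$
where $\mathrm{pr}\colon\Pi\times\A^1\to\Pi$ is the projection. Over a
point where $\cG\ne0$, the sheaf $\mathcal N_m$ is zero, or has rank one
and is ramified at a simple root of $P_m$. Thus
$\cG\otimes R^j\mathrm{pr}_!\mathcal N_m=0$ for $j\ge2$. The inductive
hypothesis, applied to these sheaves for $j=0,1$, gives the bound.

Now let $L$ be defined by $l_1=\dots=l_r=0$. On $\Pi\times\A^r$, with
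coordinates $\theta_j$ on $\A^r$, write
$\sum\theta_jl_j=\omega_0+\sum\omega_iy_i$. Let $\Pi'$ be the closure of
the graph of $(\omega_1,\dots,\omega_m)$ in
$\Pi\times\Pp^r\times(\Pp^1)^m$. Form $\cH$ on $\Pi'\times\A^m$ from the
extension by zero of $\cG\otimes\cL_{\mathbf e}(\omega_0)$. Its direct
image under the proper map to $\Pi\times\A^m$ is the sheaf of the
statement, supported on $L$ and placed in degree $2r$. By the first part,
$\mathbb D\cH$ lies in degrees $\ge-2(\dim\Pi+r)-m$ along the fiber over
$x$. Proper base change and duality finish the proof.
\end{proof}

\section{The geometry of linear families}\label{sec:geometry}

Fix $0<3\eta\le\varepsilon<1$ and put
$$\kappa:=\eta\varepsilon/4,\qquad k:=\lfloor\kappa^2n/2\rfloor.$$
From now on $c$, $C$ and implied constants are positive, depend only on
$\varepsilon$ and $\eta$, and may change from line to line. We assume that
$p$ and $n$ are large in terms of $\varepsilon$ and $\eta$. In particular,
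a bound $C^nq^{-cn}$ may be replaced by $q^{-cn}$, after decreasing $c$.
All fields lie in an algebraically closed field $\Omega$ of infinite
transcendence degree over $\fq$. The words ``algebraic'' and
``transcendental'' refer to $\cfq$ unless another field is named.

\subsection{Reduced families}
Regard polynomials of degree at most $n$ as binary forms of degree $n$.
For a space $\cV$ of forms, let $b(\cV)$ be the degree of their greatest
common divisor. Let $\iota(\cV)$ be the index in $\Omega(T)$ of the field
generated by their quotients. A curve spanning $\Pp^j$ has degree at least
$j$, so $\iota(\cV)(\dim\cV-1)\le n$. The next argument is modeled on the
construction of the Harder--Narasimhan filtration.

\begin{proposition}\label{prop:reduction}
Let $\cV$ be an $\fq$--space of polynomials of degree less than $n$, with
$\dim\cV\ge\varepsilon n$. It has a subspace of codimension at most
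$\eta n$ of the form
$$\cV^*=\{B\cdot g(\psi_0,\psi_1):g\in V\}.$$
Here $B$ is a form, $\psi:=\psi_0/\psi_1$ is a rational function of degree
$s\le1/(3\kappa)$, and $V$ is a space of forms of some degree $N$, of
dimension $h\ge8\kappa n$. They are defined over $\fq$, and over $\Omega$
the following hold:
\begin{itemize}
\item[$({\sf H}_1)$] for each nonzero form $M$ of degree at most $n$, the
multiples of $M$ in $V$ have codimension at least $\kappa\deg M$;
\item[$({\sf H}_2)$] every subspace $V'\subset V$ of codimension less than
$\kappa n$ has $\iota(V')=1$.
\end{itemize}
If $\cV$ is spanned by monomials, then so is $\cV^*$.
\end{proposition}
\begin{proof}
Let $h_0:=\dim\cV$. Subspaces $\cV'\subset\cV\otimes\Omega$ of dimension at
least $h_0/3$ have $\iota(\cV')\le4/\varepsilon$. Among them, maximize
$$\Theta(\cV'):=\dim\cV'+\kappa\,b(\cV')+\kappa n\log_2\iota(\cV').$$
Since $\Theta(\cV)\ge h_0$, a maximizer has codimension at most
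$\kappa n(1+\log_2(4/\varepsilon))\le\eta n\le h_0/3$. So two maximizers
$\cV',\cV''$ meet in dimension at least $h_0/3$. Moreover,
$$\Theta(\cV'\cap\cV'')+\Theta(\cV'+\cV'')\ge\Theta(\cV')+\Theta(\cV''),$$
because each of the three terms of $\Theta$ satisfies this inequality. For
the last term, use $[F'F'':F']\le[F'':F'\cap F'']$ for subfields $F',F''$.
Hence there is a smallest maximizer $\cV^*$. Being unique, it is stable
under $\mathrm{Aut}(\Omega/\fq)$, and so it is defined over $\fq$. If $\cV$
is spanned by monomials, then $\cV^*$ is stable under all scalings of $T$,
so it is spanned by monomials too.

Let $B$ be the greatest common divisor of $\cV^*$ and $s:=\iota(\cV^*)$.
L\"uroth's theorem gives $\psi$ and $V$. For subspaces of dimension at
least $h_0/3$, properties $({\sf H}_1)$ and $({\sf H}_2)$ follow from the
maximality of $\Theta(\cV^*)$. Smaller subspaces have codimension more than
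$h_0/3\ge4\kappa n$ in $V$.
\end{proof}

A \emph{reduced family} is a coset $\cB:=A+\cV^*$, with $A\in\fq[T]$ monic
of degree $n$, which is not composite. We fix one until the end of Section
\ref{sec:patterns}. Put $F:=\gcd(A,B)$, $A_1:=A/F$ and $B_1:=B/F$. For a
point $w=(t:g)$ of the projective closure $\Pp^h$ of $V$, set
$$f_w:=tA_1+B_1\,g(\psi_0,\psi_1).$$
This form is never zero, because $B_1$ vanishes at $\infty$ and $A_1$ does
not. We write $f_g$ when $t=1$, so that the elements of $\cB$ are the
$Ff_g$.

View $g$ as a polynomial in $U$, and put $\alpha:=A_1/(B_1\psi_1^N)$. Near
a transcendental point, $\psi$ is \'etale (as $s<p$) and $f_w$ is a unit
times $t\alpha+g(\psi)$. Since $\cB$ is not composite, $\alpha$ and $\psi$
generate $\fq(T)$. Therefore
\begin{equation}\label{eq:separate}
z\ne z'\text{ transcendental and }\psi(z)=\psi(z')
\quad\Longrightarrow\quad\alpha(z)\ne\alpha(z').
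\end{equation}

\subsection{Points in general position}

\begin{lemma}\label{lem:jets}
Let $V'\subset V$ be a subspace of codimension at most $2\kappa n$, defined
over a field $\K'$. Let $u_1,\dots,u_j$ be algebraically independent over
$\K'$, with $j\le2k+1$. Then $V'\to\Omega[U]/\prod_i(U-u_i)^{3s}$ is
surjective.
\end{lemma}
\begin{proof}
The subspace of $V'$ vanishing to order $3s$ at $u_1,\dots,u_{i-1}$ has
dimension at least $4\kappa n>3s(n/p+1)$. So it contains $3s$ polynomials
over $\K'(u_1,\dots,u_{i-1})$ whose degrees are distinct modulo $p$. Their
Wronskian is nonzero, since its leading coefficient is a nonzero multiple
of a Vandermonde determinant. Thus it does not vanish at $u_i$, and the
lemma follows by induction on $i$.
\end{proof}

For $u\in\Pp^1(\Omega)$, let $\phi(u)$ be evaluation at $u$, as a linear
form on $V$. For a finite set $S\subset\Pp^1(\Omega)$, let $\rho(S)$ be the
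rank of $\phi(S)$, and put
$$\tau(S):=\trdeg(\cfq(S)/\cfq),\qquad\delta(S):=\rho(S)-\tau(S).$$
The next result is a quantitative form of the classical trisecant lemma.

\begin{proposition}\label{prop:position}
If $\rho(S)\le2k$, then $\delta(S)\ge0$ and all linear relations among the
$\phi(u)$, $u\in S$, are supported on one subset with at most
$4\delta(S)/\kappa$ elements. In particular,
$|S|-\rho(S)\le4\delta(S)/\kappa$.
\end{proposition}
\begin{proof}
Choose $S_0\subset S$ maximal with $\rho(S_0)\le4\delta(S_0)$; the empty
set has this property. Let $\K'$ be the algebraic closure of $\cfq(S_0)$,
and let $V'\subset V$ be the subspace vanishing on $S_0$. By Lemma
\ref{lem:jets}, points of $S$ algebraically independent over $\K'$ give
independent forms on $V'$. Hence $\delta(S)\ge\delta(S_0)\ge0$.

We claim that no set $S_1\subset S$ with $|S_1|\ge2$ is minimally dependent
on $V'$. Suppose that $S_1$ is such a set, with relation
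$\sum c_u\phi(u)=0$ on $V'$, all $c_u\ne0$. Let $S_2\subset S_1$ be a
transcendence basis of $\K'(S_1)/\K'$. It is a proper subset; write
$|S_2|=j$ and $|S_1\setminus S_2|=e+1$. Scale the relation so that $c_u=1$
for one $u\notin S_2$. Then the linear form
$$v:=\sum_{u\in S_2}c_u\phi(u)=-\sum_{u\in S_1\setminus S_2}c_u\phi(u)$$
on $V'$ satisfies $\trdeg(\K'(v)/\K')\le2e+1$. By Lemma \ref{lem:jets}, the
map $(c_u,u)_{u\in S_2}\mapsto\sum c_u\phi(u)$ has injective differential
at our point. So $S_2$ is algebraic over $\K'(v)$, and $j\le2e+1$.

If $e=0$, then $S_1=\{u,u'\}$ with $u$ transcendental over $\K'$, and every
quotient of elements of $V'$ over $\K'$ takes the same value at $u$ and
$u'$. This contradicts $({\sf H}_2)$. So $e\ge1$. Adding $S_1$ to $S_0$ now
raises $\delta$ by $e$ and raises $\rho$ by $j+e\le4e$. This contradicts the
maximality of $S_0$ and proves the claim.

By the claim, every relation is supported on the set of $u\in S$ for which
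$\phi(u)$ vanishes on $V'$. This set has rank $\rho(S_0)\le4\delta(S)$,
which is less than $\kappa n$, and $({\sf H}_1)$ bounds its size.
\end{proof}

\subsection{Multiple roots}
Fix algebraically independent $a_1,\dots,a_k\in\Omega$. Put
$u_i:=\psi(a_i)$, and let $\K$ be the algebraic closure of
$\fq(a_1,\dots,a_k)$. For $0\le m\le k$, let $W_m\subset\Pp^h$ be the set
of $w$ such that $a_1,\dots,a_m$ are multiple roots of $f_w$. By Lemma
\ref{lem:jets}, it is a linear space of dimension $h-2m$.

Let $w=(t:g)\in W_m$. An index $i\le m$ is \emph{good} if $a_i$ is exactly
a double root. We attach weights to two kinds of roots $z$ of $f_w$.
\begin{itemize}
\item A \emph{base root} is a root which is a zero of $B_1$, say of order
$b_z$. These occur only when $t=0$. With $H:=B_1g(\psi_0,\psi_1)/A_1$, its
weight is $r_z:=\ord_z(dH)-b_z+1\in[0,\infty]$.
\item A \emph{bad root} is any other root which is multiple or is a zero of
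$B$, and which satisfies $\psi(z)\ne u_i$ for all good $i$. Its weight
$r_z$ is its multiplicity.
\end{itemize}
Let $r(w)$ be the sum of these weights. It is a constructible function on
$W_m$, and at least $m-r(w)$ indices are good.

\begin{proposition}\label{prop:multiple}
If $w$ is a generic point of an irreducible $\K$--subvariety of $W_m$ of
codimension $e\le k$, then $r(w)\le C(e+n/p)$.
\end{proposition}
\begin{proof}
Write $w=(t:g)$ with $t\in\{0,1\}$. Then $g$ has transcendence degree at
least $h-2m-e$ over $\K$. Since $a_1,\dots,a_m$ are algebraic over
$\cfq(g)$, we get $\trdeg(\cfq(g)/\cfq)\ge h-m-e$. By Lemma \ref{lem:jets},
each index which is not good imposes a further independent condition. So at
least $m-e$ indices are good.

We shall use the following remark. Suppose that $g$ lies in an affine
subspace of $V$ of codimension $j\le2\kappa n$, defined over a field $\K'$
of transcendence degree at most $\nu$. At least $m-\nu$ of $a_1,\dots,a_m$
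are algebraically independent over $\K'$. Computing the transcendence degree
of $g$ over $\K\K'$ with Lemma \ref{lem:jets}, we find
$h-2m-e-\nu\le h-j-2(m-\nu)$, that is,
\begin{equation}\label{eq:count}
j\le e+3\nu.
\end{equation}

\emph{Bad roots.} Let $S$ be the image under $\psi$ of the transcendental
roots with multiplicity between $2$ and $p-1$. The minimal polynomial over
$\cfq(g)$ of such a root is separable, and its square divides $f_w$. Hence
$\partial g$ vanishes on $S$ for every derivation $\partial$ of $\cfq(g)$
over $\cfq$. These $\partial g$ span a space of dimension at least $h-m-e$,
so $\rho(S)\le m+e$. The good indices give $\tau(S)\ge m-e$. By Proposition
\ref{prop:position}, $|S|\le m+Ce$. Thus at most $Ce$ elements of $S$ are
not of the form $u_i$ with $i$ good. At most $n/p$ roots have multiplicity
$p$ or more. So the number $\nu$ of transcendental bad roots is at most
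$Ce+n/p$.

Let $\sigma$ be the total weight of the bad roots. Vanishing at them with
the given multiplicities determines $g$ modulo a form of degree between
$\sigma/s$ and $\sigma$. By $({\sf H}_1)$ and \eqref{eq:count},
$\kappa\sigma/s\le e+3\nu$, as required.

\emph{Base roots.} Here $t=0$. Choose integers $0\le r_z'\le r_z$ with sum
$\sigma':=\min(n,\sum r_z)$, where $z$ runs over the base roots. The
conditions $\ord_z(dH)\ge b_z-1+r'_z$ define a subspace $V'\ni g$ over
$\cfq$. Its codimension is at most $e$, by \eqref{eq:count}. On $V'$, the
Taylor expansion of $H$ at $z$ below order $b_z+r_z'$ involves only
exponents which are positive multiples of $p$. So at most $2n/p$ further
linear conditions force $g(\psi_0,\psi_1)$ to vanish to order $r'_z$ at each
$z$. By $({\sf H}_1)$, $\kappa\sigma'/s\le e+2n/p$. This gives $\sigma'<n$,
so $\sigma'=\sum r_z$ and the proof is complete.
\end{proof}

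\section{The cohomology of the variety of roots}\label{sec:cohomology}

For $d\ge2k$, consider the $\fq$--variety
$$X_d:=\{(g,x_1,\dots,x_d)\in V\times(\Pp^1)^d:\
f_g(x_l)=0,\ B(x_l)\ne0,\ x_l\ne x_{l'}\ (l\ne l')\}.$$
The group $\mathbb S_d$ acts on it. Let $\Gamma_m$ be the subgroup generated
by the transpositions $(2i-1,2i)$ with $i\le m$. The \emph{odd part} of an
object with a $\Gamma_m$--action is the summand on which all these
transpositions act by $-1$.

\begin{theorem}\label{th:vanishing}
The $\Gamma_k$--odd part of $H^i_c(X_{d,\cfq},\Ql)$ vanishes for
$i>2h-cn$.
\end{theorem}

We may work over $\K$. Let $\overline X$ be the closure of $X_d$ in
$\Pp^h\times(\Pp^1)^d$; it is finite over $\Pp^h$. Let $\cF$ be the
extension by zero of $\Ql$ from $X_d$ to $\overline X$, and let
$\cM:=\mathbb D\cF\in\pD^{\ge-h}$.

\subsection{The local structure at generic double roots}
Fix $m$ with $k/2\le m\le k$. Let $Y\subset\overline X$ be defined by
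$x_{2i-1}=x_{2i}=a_i$ for $i\le m$. It lies over $W_m$, and $\Gamma_m$ fixes
it pointwise. Fix a closed point $x\in Y$ whose image $w_0\in W_m$ satisfies
$r:=r(w_0)\le m/30$.

Choose an affine chart $\A^h$ at $w_0$. We take $t=1$ if $t(w_0)\ne0$, and
otherwise set one $\fq$--rational coordinate of $g$ equal to $1$. The
directions of the chart along which $t$ is constant form a subspace
$V_0\subset V$ of codimension at most $1$. Let $\cO$ be the henselian local
ring at $w_0$. Over $\cO$, the scheme $f_w=0$ is a disjoint union of finite
schemes $\cR_z$, one for each root $z$ of $f_{w_0}$.

Let $d_z$ be the number of coordinates of $x$ equal to $z$. Consider the
space of $d_z$--tuples of distinct points in the fibers of
$\cR_z\setminus\{B=0\}$. Let $\cE_z$ be the direct image with compact
supports of its constant sheaf on $\operatorname{Spec}\cO$. Then
\begin{equation}\label{eq:factor}
H^j_x(\overline X,\cF)=H^j_{w_0}\Big(\operatorname{Spec}\cO,\
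\mathbf 1_{t\ne0}\otimes\bigotimes_z\cE_z\Big),
\end{equation}
where $\mathbf 1_{t\ne0}$ is the constant sheaf on $t\ne0$, extended by
zero.

For a simple root which is not a zero of $B$, the sheaf $\cE_z$ is constant.
For a base root of weight $0$ we have $p\nmid b_z$, and $H$ is the $b_z$th
power of a local coordinate $v$. Then $\cR_z\simeq\{v^{b_z}=-t\}$, so on
$t\ne0$ the sheaf $\cE_z$ is a pullback under $t$. The next lemma shows that
roots of positive weight involve few parameters, even when their
multiplicity is large. Its proof is Tougeron's argument for finite
determinacy.

\begin{lemma}\label{lem:parameters}
Let $z$ be a root of positive weight. There are a pointed variety
$(\Pi_z,o_z)$ of dimension at most $5r_z$, a sheaf $\cG_z$ on $\Pi_z$, and a
subscheme $L_z\subset\Pi_z\times\A^h$ through $(o_z,w_0)$, such that:
\begin{enumerate}
\item $L_z$ is defined by equations of degree at most $1$ in $w$;
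\item $L_z\to\A^h$ is \'etale at $(o_z,w_0)$;
\item on $t\ne0$, the sheaf $\cE_z$ is the pullback of $\cG_z$ under the
resulting map $\operatorname{Spec}\cO\to\Pi_z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose the coordinate $T$ so that $z=0$. For a bad root, let $\Pi_z$ be the
space of monic polynomials $R$ of degree $r_z$, with $o_z:=T^{r_z}$, and
define $L_z$ by $R\mid f_w$. Then (1) is clear, (2) is Hensel's lemma, and
(3) holds because $\cR_z=\{R=0\}$.

For a base root, put $b:=b_z$ and write $H=T^bG/A_1$, where the polynomial
$G$ is linear in $g$. Then $\cR_z$ is defined by $H+t=0$, and
$$TH'=T^b\Phi/A_1^2,\qquad\Phi:=(bG+TG')A_1-TGA_1'.$$
At $w_0$ we have $\ord_0G\le\ord_0\Phi=r_z$. Consider the triples
$(\tilde t,R,\tilde G)$ with $\tilde t$ a scalar, $R$ monic of degree $r_z$
and $\deg\tilde G\le2r_z$. They form an affine space of dimension $3r_z+2$.
Define $L_z$ by
$$\tilde t=t,\qquad R\mid\Phi,\qquad G\equiv\tilde G\pmod{TR^2},$$
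and let $o_z$ be the solution over $w_0$ with $R=T^{r_z}$. Again (1) and (2)
hold. Let $\Pi_z$ be an \'etale neighborhood of $o_z$ over which the part of
the scheme $\tilde tA_1+T^b\tilde G=0$ through $T=0$ splits off. Define
$\cG_z$ from this part as $\cE_z$ was defined from $\cR_z$.

Let $\cO\{T\}$ be the henselization of $\cO[T]$ at $(w_0,0)$. For (3), it
suffices to find an $\cO$--automorphism of $\cO\{T\}$ which takes $H$ to
$\tilde H:=T^b\tilde G/A_1$. In this ring $TH'=T^bR\gamma$ with $\gamma$ a
unit, and $\tilde H-H=T^{b+1}R^2\gamma_1$ for some $\gamma_1$. Taylor's
formula gives
$$H(T+Ty)=H+T^bR\gamma\,y+T^by^2H_2(T,y),$$
with $H_2$ a rational function regular at the origin. Put $y=TR\xi$. Then
$H(T+Ty)=\tilde H$ follows from
$$\gamma\xi+T\xi^2H_2(T,TR\xi)=\gamma_1.$$
This has a solution $\xi\in\cO\{T\}$ by Hensel's lemma, and
$T\mapsto T+T^2R\xi$ is the required automorphism.
\end{proof}

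\begin{lemma}\label{lem:costalk}
The $\Gamma_m$--odd part of $H^j_x(\overline X,\cF)$ vanishes for
$j>2h-m/2$.
\end{lemma}
\begin{proof}
Let $m'\ge m-r$ be the number of good indices; in this proof $i$ runs over
them. Let $Z_i$ be the set of roots of $f_{w_0}$ above $u_i$. It is the whole
fiber if $t(w_0)=0$, and it is $\{a_i\}$ otherwise, by \eqref{eq:separate}.
All these roots are double, and they are the only ones not yet discussed.

At $z\in Z_i$, use $U=\psi$ as a coordinate. Then $\cR_z$ is defined by
$g(U)+t\alpha_z(U)$, where $\alpha_z$ is the branch of $\alpha$ at $z$. This
function has a unique critical point $\xi_z\in\cO$ lifting $u_i$. Let
$\beta_z\in\cO$ be the critical value. Completing the square gives
$\cR_z\simeq\{v^2=\beta_z\}$. Hence $\cE_z$ equals
$$\Ql,\qquad\Ql\oplus\cL_\chi(\beta_z),\qquad
\cL_\chi(\beta_z^2)\oplus\cL_\chi(\beta_z)$$
for $d_z=0,1,2$ respectively, and vanishes for $d_z>2$. For $z=a_i$ we have
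$d_z=2$, and the odd part is $\cL_\chi(\beta_{a_i})$.

The differential of $\beta_z$ at $w_0$ is
$(\dot t,\dot g)\mapsto\alpha(z)\dot t+\dot g(u_i)$. Further, all the
$\beta_z$ with $z\in Z_i$ agree on $t=0$. By \eqref{eq:separate},
\begin{equation}\label{eq:unit}
\beta_z-\beta_{a_i}\in t\,\cO^\times\qquad(z\in Z_i,\ z\ne a_i).
\end{equation}
Put $R_i:=\prod_{z\in Z_i}(U-\xi_z)$. By Lemma \ref{lem:jets} and Nakayama's
lemma, there are $e_i\in V_0\otimes\cO$ with $e_i\equiv1\pmod{R_i^2}$ and
$e_i\equiv0\pmod{R_{i'}^2}$ for $i'\ne i$.

Take an \'etale neighborhood of $w_0$ on which these objects are defined and
\eqref{eq:unit} holds. Let $\Pi_0$ be its subvariety where all $\beta_{a_i}$
vanish. After shrinking, $\Pi_0$ is smooth of dimension $h-m'$. The map
$$\Psi\colon\Pi_0\times\A^{m'}\to\A^h,\qquad
(w,y)\mapsto w+\sum_iy_ie_i(w),$$
is \'etale at $(w_0,0)$ and preserves $t$. It leaves each $\xi_z$ unchanged,
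and so $\Psi^*\beta_z=\beta_z(w)+y_i$ for $z\in Z_i$.

Let $\Pi:=\Pi_0\times\prod_z\Pi_z$, the product being over the roots of
positive weight. Then $\dim\Pi\le h-m'+5r$. Substitute $\Psi(w,y)$ in the
equations of all the $L_z$. This defines $L\subset\Pi\times\A^{m'}$ by
equations of degree at most $1$ in $y$, and $L\to\A^h$ is \'etale at the base
point. Near this point, the part of the sheaf in \eqref{eq:factor} which is
odd for the good transpositions is a direct sum of sheaves
$$\cG\otimes\bigotimes_i\cL_\chi(P_i(y_i)),\qquad
P_i(y)=y\prod_{z\in Z_i\setminus\{a_i\}}(y+\beta_z(w))^{j_z},\quad
j_z\in\{0,1,2\}.$$
Here $\cG$ is a sheaf on $\Pi$ which vanishes on $t=0$. By \eqref{eq:unit},
$y=0$ is a simple root of $P_i$ wherever $t\ne0$. Lemma \ref{lem:local} now
gives vanishing above degree
$$2(h-m'+5r)+m'\le2h-m+11r\le2h-m/2.\qedhere$$
\end{proof}

\begin{proposition}\label{prop:slice}
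The $\Gamma_m$--odd part of $\cM|_Y$ is concentrated in degrees
$\ge-2h+cn$.
\end{proposition}
\begin{proof}
Let $Y_0\subset Y$ be the preimage of the closure of
$\{w\in W_m:r(w)>m/30\}$. Since $p$ is large, Proposition
\ref{prop:multiple} gives $\dim Y_0\le h-2m-cn$. Let $i$ and $j$ be the
inclusions of $Y_0$ and of its complement in $Y$. Let $\cM^-$ be the odd part
of $\cM|_Y$, and consider the triangle
$$i_*i^!\cM^-\to\cM^-\to Rj_*j^*\cM^-.$$
By (P1), $\cM^-\in\pD^{\ge-h-2m}$. So by (P2) the first term lies in degrees
$\ge-2h+cn$. By Lemma \ref{lem:costalk}, the last term lies in degrees
$\ge-2h+m/2$.
\end{proof}

\subsection{Proof of Theorem \ref{th:vanishing}}
Let $\pi\colon\overline X\to(\Pp^1)^{2k}$ be given by $x_1,\dots,x_{2k}$. For
$J\subset\{1,\dots,2k\}$, let $E_J\simeq\A^{2k-|J|}$ be the set where
$x_l=a_{\lceil l/2\rceil}$ holds exactly for $l\in J$. The group $H^i_c(X_d)$
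is dual to $H^{-i}(\overline X,\cM)$. Filtering by $|J|$ gives a
$\Gamma_k$--equivariant spectral sequence for the latter, whose terms are
direct sums of the groups
$$H_J^{-i}:=H^{-i}_c(E_J,R\pi_*\cM)=H^{-i}_c(\pi^{-1}E_J,\cM).$$

Suppose first that $2k-|J|\le k/2$. Then $J$ contains at least $k/2$ pairs
$\{2i-1,2i\}$. The $J$--component of an odd vector is odd for the
corresponding transpositions. By Proposition \ref{prop:slice}, after
renumbering, it vanishes for $i>2h-cn$.

For the remaining $J$, it suffices to prove that
\begin{equation}\label{eq:artin}
H_J^{-i}=0\quad\text{for }i>2h-c(2k-|J|).
\end{equation}
Partition $(\Pp^1)^{2k}$ into irreducible strata on which $R\pi_*\cF$ has
lisse cohomology sheaves. Delete those closures of strata which do not meet
$E_J$. This leaves an open neighborhood of $E_J$. Let $x$ be a generic point
of a remaining stratum, over which $X_d$ has nonempty fiber. Put
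$S:=\{\psi(x_1),\dots,\psi(x_{2k})\}$, with invariants $\rho,\tau,\delta$.
The fiber has dimension at most $h-\rho$, and the stratum has dimension at
most $\tau$. So the stratum contributes to perverse degrees at most
$2(h-\rho)+\tau=2h-\rho-\delta$.

By \eqref{eq:separate}, an element of $S$ which is the image of two different
$x_l$ is algebraic. For $l\in J$, the point $x_l$ specializes to
$a_{\lceil l/2\rceil}$, so it is transcendental. Hence
$\prod_{l\in J}(U-\psi(x_l))$ is square--free. It specializes to a divisor of
$\prod_i(U-u_i)^2$. Lemma \ref{lem:jets} and the semicontinuity of rank give
$\rho\ge|J|$.

Next, $S$ has at most $|S|-\tau$ algebraic elements, so
$2k-|S|\le s(|S|-\tau)$. Together with Proposition \ref{prop:position}, this
gives $2k-\rho\le C\delta$, with $C\ge1$. Therefore
$$\rho+\delta\ge\rho+(2k-\rho)/C\ge|J|+(2k-|J|)/C.$$
Thus, near $E_J$, the dual $R\pi_*\cM$ of $R\pi_*\cF$ has perverse degrees at
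least $-2h+|J|+(2k-|J|)/C$. The variety $E_J$ is affine and is locally
defined by $|J|$ equations. So (P1) and (P3) give \eqref{eq:artin}. \qed

\section{The distribution of factorization patterns}\label{sec:patterns}

\subsection{Sums of the M\"obius function}
We use the classical evaluation of a Ramanujan sum. For $D$ monic of degree
$d\ge1$ over any finite field of characteristic $p$,
\begin{equation}\label{eq:ramanujan}
\mu(D)=\sum_{\deg R<d,\ (R,D)=1}\mathbf e(R_{d-1}),
\end{equation}
where $R_{d-1}$ is the coefficient of $T^{d-1}$. Indeed, after M\"obius
inversion, the sum over the multiples of each proper divisor of $D$ vanishes.

Further, a polynomial $R$ of degree at most $n$ is prime to $D$ if and only
if $RR_1+DR_2=1$ for some $R_1,R_2$ with $\deg R_1<d$ and $\deg R_2<n$. The
pair $(R_1,R_2)$ is then unique. Thus a product of two polynomials, a
coprimality condition, or a factor $\mu(D)$ can each be encoded in a sum of
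the form \eqref{eq:katz}, using $O(n)$ variables and $O(n)$ equations.

\begin{proposition}\label{prop:mobius}
For $2k\le d\le n$, with $D$ running over the monic polynomials of degree $d$
prime to $B$,
$$\Big|\sum_{g\in V(\fq)}\ \sum_{D\mid f_g}\mu(D)\Big|\le q^{h-cn}.$$
\end{proposition}
\begin{proof}
Let $s_\nu$ be the same sum over $\mathbb F_{q^\nu}$. By the remarks above,
$(s_\nu)$ has complexity at most $C^n$.

Consider the permutation representation of Frobenius on the distinct roots of
$f_g$ which are not zeros of $B$. On it, $\det(1-x\,\mathrm{Frob})$ is
$\prod(1-x^{\deg P})$, over the primes $P\mid f_g$ with $P\nmid B$. So the
inner sum is $(-1)^d$ times the trace on its $d$th exterior power. Hence
$(-1)^ds_\nu$ is the alternating trace of $\mathrm{Frob}^\nu$ on the sign
component of $H^*_c(X_d)$. This component lies in the odd part. By Deligne
\cite{Del80}, the eigenvalues on $H^i_c$ have modulus at most $q^{i/2}$. So
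Theorem \ref{th:vanishing} shows that $s_\nu q^{-\nu(h-cn)}$ is bounded. Now
apply Lemma \ref{lem:transfer}.
\end{proof}

\subsection{Rough patterns}

\begin{proposition}\label{prop:patterns}
If $F=1$ and $\bl,\bl'$ are $\varepsilon$--rough, then
$$\big||\cB^{sq}_\bl|/\cT(\bl)-|\cB^{sq}_{\bl'}|/\cT(\bl')\big|\le q^{h-cn}.$$
\end{proposition}
\begin{proof}
Let $s_\nu(\bl)$ be the value of $|\cB^{sq}_\bl|/\cT(\bl)$ over
$\mathbb F_{q^\nu}$. Let $n_1,\dots,n_j$ be the parts of $\bl$, so that
$j\le1/\varepsilon$. Then $s_\nu(\bl)$ is the sum of
$\Lambda(f_1)\cdots\Lambda(f_j)$ over the monic $f_i$ of degrees $n_i$ whose
product lies in $\cB$ and is prime to its derivative. Here $\Lambda$ is the
von Mangoldt function, which satisfies
\begin{equation}\label{eq:mangoldt}
\Lambda(f)=-\sum_{D\mid f}\mu(D)\deg D.
\end{equation}
So $(s_\nu(\bl))$ has complexity at most $C^n$.

As $F=1$, the variety $X_n$ is the $\mathbb S_n$--cover of the square--free
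locus of $\cB$. By orthogonality of characters,
$s_\nu(\bl)=\sum_\pi\chi_\pi(\bl)\,t_\nu(\pi)$. The sum is over the
partitions $\pi$ of $n$, and $t_\nu(\pi)$ is the alternating trace of
$\mathrm{Frob}^\nu$ on $\mathrm{Hom}_{\mathbb S_n}(\pi,H^*_c(X_n))$.

If $n-\pi_1\ge2k$, we can remove from $\pi$, $k$ times in succession, one box
from each of its last two rows. By Pieri's rule, $\pi$ has a nonzero
$\Gamma_k$--odd vector. So $t_\nu(\pi)q^{-\nu(h-cn)}$ is bounded, by Theorem
\ref{th:vanishing}.

If $n-\pi_1<2k$, the Jacobi--Trudi formula expresses $\chi_\pi$ through
permutation characters of Young subgroups having a block of size more than
$n-2k$. These characters depend only on the numbers of cycles of each length
less than $2k$. As $2k\le\varepsilon n$, we get
$\chi_\pi(\bl)=\chi_\pi(\bl')$.

It remains to apply Lemma \ref{lem:transfer} to $s_\nu(\bl)-s_\nu(\bl')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:linear}]
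Apply Proposition \ref{prop:reduction} to the space of differences of $\cA$.
By hypothesis, every coset of $\cV^*$ in $\cA$ is a reduced family.

On such a coset, $f_g$ is prime to $B_1$. So $\mu(Ff_g)$ equals
$\mu(F)\mu(f_g)$ if $f_g$ is prime to $B$, and vanishes otherwise. The first
assertion follows from Proposition \ref{prop:mobius} with
$d=n-\deg F\ge h-1\ge2k$.

For the second assertion, use Proposition \ref{prop:patterns} on the cosets
with $F=1$. On any other coset, $F$ has an irreducible factor of degree less
than $\varepsilon n$, so no $\varepsilon$--rough pattern occurs.
\end{proof}

\section{Polynomials with prescribed coefficients}\label{sec:prescribed}

We now consider reduced families for which $\cV^*$ is spanned by monomials
other than $1$, and $A(0)\ne0$. They have the form
\begin{equation}\label{eq:monomial}
\cB=\{A+T^ag(T^s):g\in V\},\qquad V=\langle U^j:j\in J\rangle,
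\qquad a\ge1,\quad0\in J.
\end{equation}
In particular $F=1$. It remains to evaluate the contribution of the divisors
of small degree in \eqref{eq:mangoldt}.

\subsection{The number of relations}
A \emph{relation} is a linear form $v$ on $\fq[U]$ which vanishes on $V$ and
on the multiples of some square--free polynomial prime to $U$. Let $M_v$ be
the monic such polynomial of least degree. Then $v_j:=v(U^j)=\sum c_uu^j$,
where $u$ runs over the roots of $M_v$ and all $c_u\ne0$. The next proof is a
tensor power argument.

\begin{lemma}\label{lem:relations}
For $1\le d\le2k$, the number $N_d$ of relations with $\deg M_v=d$ is at most
$C^dq^{(1-\kappa/4)d}$.
\end{lemma}
\begin{proof}
Put $m:=\lfloor2k/d\rfloor$, so that $k\le md\le2k$. Consider the variety of
tuples $(M,v_0,\dots,v_{n-1})$ such that $M$ is monic of degree $md$, the
sequence $(v_j)$ satisfies the recurrence with characteristic polynomial $M$,
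and $v_j=0$ for $j\in J$. Its degree is at most $2^n$.

Consider its open subset where $M$ is square--free and prime to $U$, and all
$c_u\ne0$. There, the set $S$ of roots of $M$ satisfies
$\delta(S)\ge\kappa md/4$, by Proposition \ref{prop:position}. So a point of
this subset has transcendence degree at most
$$\tau(S)+md-\rho(S)\le(1-\kappa/4)md.$$
Let $Z$ be the closure of its projection to the coordinates
$v_0,\dots,v_{2md-1}$. Then $\deg Z\le2^n$ and $\dim Z\le(1-\kappa/4)md$.

For $1\le l\le m$, put $\omega_l(j):=(2j+1-2d(2l-1))^2-(2j+1)^2$. These are
affine functions of $j$ with distinct slopes. On the window
$2d(l-1)\le j<2dl$, the function $\omega_l$ is strictly the smallest. Put
$\omega:=\min_l\omega_l$. Let $Z_0$ be the flat limit, as $\theta\to0$, of
the image of $Z$ under $v_j\mapsto\theta^{-\omega(j)}v_j$. Its degree and
dimension are at most those of $Z$.

Take any relations $v^{(1)},\dots,v^{(m)}$ counted by $N_d$, and let $\theta$
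be transcendental. The sequence $\sum_l\theta^{\omega_l(j)}v_j^{(l)}$
vanishes on $J$ and has $md$ distinct characteristic roots. So it gives a
point of $Z$. After rescaling, its limit is the point of $Z_0\cap\fq^{2md}$
which agrees with $v^{(l)}$ on the $l$th window. A relation counted by $N_d$
is determined by $2d$ consecutive values. Hence \eqref{eq:points} gives
$N_d^m\le2^nq^{(1-\kappa/4)md}$. The lemma follows, since $n/m\le Cd$.
\end{proof}

\subsection{The number of irreducible polynomials}

\begin{proposition}\label{prop:primes}
The family \eqref{eq:monomial} contains $(\mathfrak S+O(q^{-cn}))\,q^h/n$
irreducible polynomials, where $\mathfrak S$ is given by \eqref{eq:series}
below. We have $\mathfrak S\ge(\log n)^{-C}$, and $\mathfrak S=1+O(q^{-c})$
if $s=1$.
\end{proposition}
\begin{proof}
Let $P\ne T$ and $Q\ne U$ denote primes of $\fq[T]$ and $\fq[U]$, and write
$|Q|:=q^{\deg Q}$. Define numbers $m_d$ by
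$$\sum_dm_dx^d:=q^{-h}\sum_{g\in V(\fq)}\prod_QF_Q(g,x),\qquad
F_Q(g,x):=\prod_{P\mid Q(T^s),\ P\mid f_g}(1-x^{\deg P}).$$
By \eqref{eq:mangoldt} and Proposition \ref{prop:mobius},
\begin{equation}\label{eq:truncated}
q^{-h}\sum_{f\in\cB}\Lambda(f)=-\sum_{d\le2k}d\,m_d+O(q^{-cn}).
\end{equation}

The function $F_Q$ depends only on $g$ modulo $Q$, and it equals $1$ outside
at most $s$ classes. Expand it as
$\sum_v\widehat F_Q(v,x)\,\mathbf e(v(g))$, over the linear forms $v$ on
$\fq[U]/Q$. Put $E_Q(x):=\widehat F_Q(0,x)$. The other coefficients are
divisible by $x^{\deg Q}$. By orthogonality, for $d\le2k$ the number $m_d$ is
the coefficient of $x^d$ in $E(x)K(x)$, where
$$E:=\prod_QE_Q,\qquad
K:=1+\sum_{1\le\deg M_v\le2k}\ \prod_{Q\mid M_v}
\frac{\widehat F_Q(v_Q,x)}{E_Q(x)}.$$
The sum is over relations $v$, and $v_Q$ is the component of $v$ modulo $Q$.

Put $\gamma:=\kappa/(8s)$ and let $|x|\le q^\gamma$. Then
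$|F_Q|\le2^s|Q|^{\kappa/8}$. Hence $E_Q-1$ and the other coefficients are
$O(|Q|^{\kappa/8-1})$, and in particular $|E_Q|\ge1/2$. By Lemma
\ref{lem:relations},
$$|K(x)-1|\le\sum_{d\ge1}C^dq^{-\kappa d/8}=O(q^{-\kappa/8}).$$

To study $E$, put $Z_Q:=\prod_{P\mid Q(T^s)}(1-x^{\deg P}/|P|)$. As formal
series, $\prod_QZ_Q=(1-x)/(1-x/q)$. Call $Q$ \emph{exceptional} if $Q(T^s)$
shares a root with
$$\prod_{\zeta^s=1,\ \zeta\ne1}\big(\zeta^{-a}A(\zeta T)-A(T)\big).$$
This polynomial is nonzero by \eqref{eq:separate}, so at most $sn$ primes are
exceptional. For them, $|E_Q/Z_Q|\le2$ and $E_Q(1)/Z_Q(1)=1+O(1/|Q|)$.

For any other $Q$, each $f_g$ has at most one root above each root of $Q$. So
at most one $P\mid Q(T^s)$ divides $f_g$, and then $\deg P=\deg Q$.
Conversely, each $P\mid Q(T^s)$ of this degree divides $f_g$ for exactly one
class of $g$ modulo $Q$. It follows that
$E_Q/Z_Q=1+O(|Q|^{2\gamma-2})$.

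Thus $EK$ is holomorphic on $|x|\le q^\gamma$ and bounded there by
$C^nq^\gamma$. By Cauchy's estimates, the right--hand side of
\eqref{eq:truncated} is $\mathfrak S+O(q^{-cn})$, where
\begin{equation}\label{eq:series}
\mathfrak S:=-(EK)'(1)=\frac{q}{q-1}\,K(1)\prod_Q\frac{E_Q(1)}{Z_Q(1)}.
\end{equation}
The number $K(1)$ is real, by the symmetry $v\mapsto-v$. The sum of $1/|Q|$
over the exceptional $Q$ is at most $\log\log n+O(1)$, as one sees by
separating the degrees at $\log n$. This gives
$\mathfrak S\ge(\log n)^{-C}$. If $s=1$, then $E_Q=Z_Q$ for all $Q$, so
$\mathfrak S=1+O(q^{-c})$.

Finally we discard proper prime powers. Such a polynomial has the form
$D^2D_1$ with $\deg D\ge n/3$. For each value of $\deg D$, the variety of
triples $(g,D,D_1)$ with $f_g=D^2D_1$ has degree at most $3^n$. It is finite
over $V$, and $r(w)\ge n/3$ on its image. By Proposition \ref{prop:multiple}
with $m=0$, its dimension is at most $h-cn$. By \eqref{eq:points}, $\cB$
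contains at most $q^{h-cn}$ proper prime powers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Apply Proposition \ref{prop:reduction}, with parameters $\varepsilon/2$ and
$\varepsilon/6$, to the span of the $T^i$ with $i\in I\setminus\{0\}$. We get
$\cV^*=\langle T^{a+sj}:j\in J\rangle$, with $a\ge1$ and $0\in J$. Split
$\cA$ into cosets $A+\cV^*$.

Suppose that a coset with $A(0)\ne0$ is composite. Then $T^s$ and $A/T^a$
generate a field $\fq(T^l)$ with $l\mid s$ and $l\ge2$. Since $A(0)\ne0$, we
have $l\mid a$, and the coset lies in $\fq[T^l]$. So the cosets which are not
reduced families of the form \eqref{eq:monomial} lie in $T\fq[T]$ or in one
of these rings $\fq[T^l]$. By hypothesis, each of these at most $s$ spaces
meets $\cA$ in a proper affine subspace. Such cosets therefore make up a
proportion at most $s/q$ of $\cA$.

On every other coset $\cB$, Propositions \ref{prop:patterns} and
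\ref{prop:primes} give
$$|\cB^{sq}_\bl|=\cT(\bl)\,|\cB|\,\big(\mathfrak S+O(q^{-cn})\big).$$
This proves the lower bound.

Fewer than $\varepsilon n$ elements of $I$ lie outside $a+sJ$. So the
additional hypothesis forces $s=1$, and then $\mathfrak S=1+O(q^{-c})$. In
this case the discarded cosets lie in $T\fq[T]$ and contain no polynomial
with pattern $\bl$. This proves the second estimate.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{A family of Gao, Howell and Panario}
The family $\{T^n+Tg+1:\deg g<j\}$ of \cite{GHP99} is treated in
\cite[\S5.2]{MPP18} for $q$ large with respect to $n$. For
$\varepsilon n\le j<n$, Theorem \ref{th:main} shows that it contains
$(1+O(q^{-c}))\,q^j/n$ irreducible polynomials, uniformly in $n$. In
particular, over a fixed field of large characteristic, every large degree
$n$ admits irreducible polynomials with at most $\varepsilon n+3$ nonzero
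terms.

\subsection{Nonlinear families}
The families of \cite{MPP18} are defined by equations in the coefficients
which omit one variable and satisfy six geometric hypotheses. Suppose instead
that the equations omit the variables with index in a set $I$, and that every
residue class to every modulus $l\ge2$ misses at least $\varepsilon n$
elements of $I$. Then the family $\cA$ is a disjoint union of families with
prescribed coefficients. For $p,n\ge C$ and $\varepsilon$--rough $\bl$,
Theorem \ref{th:main} gives
$$|\cA^{sq}_\bl|=\cT(\bl)\,\big|\{f\in\cA:f(0)\ne0\}\big|\,\big(1+O(q^{-c})\big).$$
No assumption is needed on the number, the degrees or the singularities of
the equations.

\subsection{The hypotheses are needed}
Let $4\mid n$, and consider the composite family of the $g(T^2)$ with $g$
monic of degree $n/2$ and $g(0)=1$. All its discriminants are squares. By
Stickelberger's theorem, its square--free elements have an even number of
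irreducible factors. So $\mu\ge0$ on this family, and it contains no
irreducible polynomial.

Now let $p$ be odd and $4p\mid n$. The monic polynomials $g(T^p)+T$ of degree
$n$ have $n/p$ free coefficients and discriminant $1$. For the same reason,
none of them is irreducible. Hence the conclusion of Theorem \ref{th:main}
fails for odd $p\le1/\varepsilon$, however large $q$ is.

\end{document}
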